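# Separating Noether's problem from motivic triviality via induction formulae

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach finite groups to Brauer relations and compute the classes of their classifying stacks by summing a series with coefficients in the Burnside ring. For every prime $p$ this gives a $p$-group whose field of invariants over $\mathbb C$ is rational, but whose class in the Grothendieck ring of stacks is not $1$. It gives another $p$-group with rational invariants and class $1$ which fails the weak Chow Künneth property. Hence Totaro's question on the equivalence of these conditions has a negative answer. The same series yields an explicit induction formula for the class of any finite group, and shows that alternating groups have class $1$ up to $\mathbb Z[\mathbb L]$-torsion.

**Contents**

1. Introduction
2. Marks, tori, zeta series
3. Groups with rational invariants
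4. Explicit induction formulae for motivic classes

## 1 Introduction

All groups below are finite unless they are tori, and all varieties and stacks are over $\mathbb C$. The **motivic class** of a group $G$ is the class $\{BG\}$ of its classifying stack in Ekedahl's Grothendieck ring $\mathbf K$ of algebraic stacks. Here are three ways in which $BG$ can resemble a point:

- **(N)** **Noether's problem** has a positive answer: the field $\mathbb C(x_g : g\in G)^G$ is purely transcendental over $\mathbb C$.
- **(E)** $\{BG\}=1$ in $\mathbf K$.
- **(K)** The **weak Chow Künneth property** holds: $CH^*BG\to CH^*BG_F$ is surjective for every finitely generated field extension $F/\mathbb C$.

The classical obstruction to all three is the **Bogomolov multiplier** $B_0(G)$, the unramified Brauer group of the field in (N).

**Theorem 1.1** ([Sal], [Bog], [Ek2], [Tot1]). *For every prime $p$ there is a $p$-group with $B_0\neq 0$. A group with $B_0\ne0$ satisfies none of* (N), (E), (K).

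Totaro [Tot1] compared six conditions: stable rationality of $BG$, triviality of its birational motive, (E), (K), the Chow Künneth property, and the mixed Tate property. He asked whether they are equivalent. The first two follow from (N), and each of the last two implies (K). Scavia [Sc1] separated stable rationality from (E) for non-constant group schemes over fields with a biquadratic extension. To our knowledge the question has remained open for finite groups over $\mathbb C$. We answer it in the negative.

**Theorem A.** *For every prime $p$ there is a $p$-group which satisfies* (N) *but not* (E).

**Theorem B.** *For every prime $p$ there is a $p$-group which satisfies* (N) *and* (E) *but not* (K). *In particular its classifying space is not mixed Tate.*

The failure in Theorem A is systematic. Write $\mathbb L$ for the class of the affine line and put
$$\mathbf R:=\mathbf K\otimes_{\mathbb Z[\mathbb L]}\mathbb Q(\mathbb L).$$
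We write $e_i(G)$ for the **Ekedahl invariants**, recalled in Section 2.4. They vanish when (E) holds, and $e_2(G)=[B_0(G)]$.

**Theorem A′.** *Let $H$ be any group.*

1. *There is a group $G$ satisfying* (N) *with $e_4(G)=[B_0(H)]$.*
2. *In $\mathbf R$, the class $\{BH\}$ is a $\mathbb Q(\mathbb L)$-linear combination of classes of groups satisfying* (N).

We use an induction formula of Bahran [Bah] and its idempotent expansion. He sums a series with coefficients in the Burnside ring as a rational function, and obtains induction formulae by comparing its expansions in transitive sets and in primitive idempotents. We also work with such a series, one whose value at $\mathbb L^{-1}$ is the motivic class of a semidirect product.

The series also has positive consequences. Call a group $K$ **$p$-hypo-elementary** if $K/O_p(K)$ is cyclic, and **hypo-elementary** if this holds for some prime $p$.

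**Theorem C.** *Let $\mathscr C$ be a set of subgroups of $G$ which is closed under conjugation and contains the hypo-elementary subgroups. Then*
$$\{BG\}=\sum_{H\in\mathscr C}\frac{-\mu_{\mathscr C_+}(H,\infty)}{|G:H|}\,\{BH\}\ \in\mathbf R,$$
*where $\mu_{\mathscr C_+}$ is the Möbius function of $\mathscr C$ with a top element $\infty$ adjoined.*

**Theorem D.** *If $G$ is an alternating group, or if all Sylow subgroups of $G$ are abelian, then $\{BG\}=1$ in $\mathbf R$.*

Theorem D falls short of (E): it says that $\{BG\}-1$ is killed by a nonzero polynomial in $\mathbb L$. Theorems A and B are statements in $\mathbf K$ itself.

### 1.1 Outline

The main results depend on each other as follows.

$$\begin{array}{ccccc}
\text{Theorem 2.4}&\Longrightarrow&\text{Theorems A, A}'\text{, B}&&\\
\Downarrow&&&&\\
\text{Theorem 4.2}&\Longrightarrow&\text{Proposition 4.3}&\Longrightarrow&\text{Theorem D}\\
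\Downarrow&&&&\\
\text{Theorem C}&&&&
\end{array}$$

Theorem 2.4 computes the class of $D\rtimes W$ when $D$ is the kernel of an isogeny of permutation tori. The answer involves the classes of the subgroups of $W$, whereas the field of invariants involves only $W$. Section 3 exploits this difference and answers Totaro's question. Section 4 treats isogenies of degree prime to $|W|$ and is independent of Section 3.

### 1.2 Related work

1. Ekedahl [Ek1, Ek2] introduced the invariants $e_i$ and proved (E) for symmetric groups. Our Lemma 2.9 adapts his stratification argument. Martino [Mar] proved (E) for the finite subgroups of $GL_3(\mathbb C)$.

2. The class of a quasi-split torus was expressed in the Burnside ring by Rökaeus [Rök] and by Bergh [Be1]. Bergh [Be2] used it to compute classes of classifying stacks. Lemma 2.2 is a form of their formula.

3. The closest work is Scavia's [Sc1], where the discrepancy comes from tori split by a biquadratic extension of the ground field. Over $\mathbb C$ no such extension exists. We let a group $W$ play the part of the Galois group, and detect the discrepancy by Bogomolov multipliers of its subgroups. Scavia [Sc2] also found groups with $B_0=0$ that fail (E). Those groups have nontrivial unramified cohomology in degree three, so they fail (N) too.

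4. Theorem C is a motivic counterpart of Webb's formula in group cohomology [Web], and Lemma 4.4 adapts his local method. The use of class groups in Noether's problem goes back to Swan, Endo–Miyata and Lenstra. Maeda [Mae] proved (N) for $A_5$; as far as we know, (N) is open for $A_n$ with $n\ge 6$.

## 2 Marks, tori, zeta series

### 2.1 Marks and induction formulae

Let $\Omega(G)$ be the integral Burnside ring. The **mark** at $K\le G$ is the ring homomorphism $m_K[S]=|S^K|$. The marks identify $\mathbb Q\otimes\Omega(G)$ with a product of copies of $\mathbb Q$, indexed by the conjugacy classes of subgroups. The corresponding primitive idempotent $\varepsilon_K$ is a rational combination of the $[G/K']$ with $K'\le K$.

A **Brauer relation** is an element of $\Omega(G)$ whose marks vanish at all cyclic subgroups. Thus $[S]-[S']$ is a Brauer relation if and only if $\mathbb Q[S]\cong\mathbb Q[S']$.

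**Theorem 2.1** ([Bah], Theorem A and its idempotent expansion). *Let $\mathscr C$ be a set of subgroups closed under conjugation, and put $w_H=-\mu_{\mathscr C_+}(H,\infty)/|G:H|$. Then $\sum_{H\in\mathscr C}w_H[G/H]$ has mark $1$ at every member of $\mathscr C$.*

### 2.2 Quasi-split tori

The ring $\mathbf K$ is generated by the classes of algebraic stacks of finite type with affine stabilizers. The relations are cutting along closed substacks, and $\{\mathcal E\}=\mathbb L^r\{\mathcal X\}$ for a vector bundle $\mathcal E\to\mathcal X$ of rank $r$. By [Ek1], $\mathbf K$ is an algebra over
$$\mathcal O:=\mathbb Z[\mathbb L^{\pm1},(\mathbb L^n-1)^{-1}:n\ge1].$$
We put $t=\mathbb L^{-1}$.

For a $G$-variety $Z$, define an $\mathcal O$-linear map
$$b_Z\colon\Omega(G)\otimes\mathcal O\to\mathbf K,\qquad b_Z[S]=\{[(S\times Z)/G]\}.$$
We write $b$ when $Z$ is a point, so that $b[G/K]=\{BK\}$. These maps commute with induction from subgroups.

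For a lattice $M$, put $T_M=\operatorname{Hom}(M,\mathbb C^\times)$. We abbreviate $T_{\mathbb Z[S]}$ to $T_S$. It is the open torus in $\mathbb C^S$.

**Lemma 2.2.** *For a finite $G$-set $S$ there is a unique $\theta_S\in\Omega(G)[\mathbb L]$ with*
$$m_K(\theta_S)=\prod_{O\in K\backslash S}(\mathbb L^{|O|}-1)\qquad\text{for all }K\le G.$$
*It is a unit of $\Omega(G)\otimes\mathcal O$. If $G$ acts on $\mathbb C^S$ by monomial matrices which permute the axes according to $S$, then $b_{T_S}(x)=b(x\theta_S)$ for all $x$.*

*Proof.* We induct on $|S|$, for all groups at once. Define $\theta_S$ by
$$\mathbb L^{|S|}=\sum_U\operatorname{ind}_{G_U}^G\theta_U,$$
where $U$ runs over representatives of the orbits of subsets of $S$. Taking marks gives a sum over the $K$-stable subsets $U$. The formula for $m_K(\theta_S)$ follows by comparison with the expansion of $\mathbb L^{|S|}=\prod_O(1+(\mathbb L^{|O|}-1))$.

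All marks of $\theta_S$ are units of $\mathcal O$. The marks embed $\Omega(G)\otimes\mathcal O$ in a finite product of copies of $\mathcal O$. This is an integral extension, so $\theta_S$ is a unit.

Finally let $X$ be a finite $G$-set. The stack $[(X\times\mathbb C^S)/G]$ has class $\mathbb L^{|S|}b[X]$. Stratifying by the support of a vector cuts it into the stacks $[(X\times T_U)/G_U]$. For $U\ne S$, the class of this stratum is $b([X]\operatorname{ind}_{G_U}^G\theta_U)$ by induction and Frobenius reciprocity. So the stratum $U=S$ has class $b([X]\theta_S)$. ∎

**Corollary 2.3.** *If a linear character of $G$ is faithful on a normal subgroup $N$, then $\{BG\}=\{B(G/N)\}$. In particular cyclic groups satisfy* (E).

*Proof.* If $\chi$ is the character, then $[\mathbb C^\times/G]\cong[\mathbb C^\times/(G/N)]$, where the groups act through $\chi$ and $\chi^{|N|}$. Apply Lemma 2.2 with $|S|=1$ and cancel $\mathbb L-1$. ∎

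### 2.3 The zeta series

Let $W$ be a group, and let $\xi=[S]-[S']\in\Omega(W)$ with $|S|=|S'|$. The **zeta series** of $\xi$ is
$$\zeta_\xi:=\theta_{S'}/\theta_S\in\Omega(W)\otimes\mathcal O.$$
The marks show that $\zeta_\xi$ depends only on $\xi$, and that $\zeta_{\xi+\eta}=\zeta_\xi\zeta_\eta$. They also show that $t^{|S|}\theta_S$ is a polynomial in $t$ beginning with $1-[S]t$. Hence
$$\zeta_\xi=\sum_{n\ge0}\xi_nt^n,\qquad \xi_n\in\Omega(W),\quad \xi_0=1,\quad\xi_1=\xi.\tag{1}$$

For a finite $W$-module $A$, put $\widehat A=\operatorname{Hom}(A,\mathbb C^\times)$. Define an $\mathcal O$-linear map $b^A$ on $\Omega(W)\otimes\mathcal O$ by
$$b^A[W/K]=\{B(\widehat A\rtimes K)\}.$$

**Theorem 2.4.** *Let $M\subseteq\mathbb Z[S]$ be a $W$-sublattice of finite index, with quotient $A$. Then $b^A(x\theta_S)=b_{T_M}(x)$ for all $x$. If $M\cong\mathbb Z[S']$ and $\xi=[S]-[S']$, then*
$$b^A(x)=b(x\zeta_\xi),\qquad\text{and in particular}\qquad\{B(\widehat A\rtimes W)\}=b(\zeta_\xi).$$

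*Proof.* The group $G=\widehat A\rtimes W$ lies in $T_S\rtimes W$, so it acts monomially on $\mathbb C^S$. The map $b^A$ is inflation to $G$ followed by $b$. Inflation preserves $\theta_S$, as the marks show. For a $W$-set $X$, Lemma 2.2 therefore gives
$$b^A([X]\theta_S)=\{[(X\times T_S)/G]\}.$$
Since $\widehat A$ acts freely on $T_S$ with quotient $T_M$, this stack is $[(X\times T_M)/W]$. That proves the first claim. If $M\cong\mathbb Z[S']$, then $b_{T_M}(x)=b(x\theta_{S'})$ by Lemma 2.2. Now replace $x$ by $x/\theta_S$. ∎

**Example 2.5.** Let $W=C_2\times C_2$, with subgroups $H_0,H_1,H_2$ of order two. Brauer's induction formula for $W$ is the relation
$$\xi=[W/1]+2[W/W]-\textstyle\sum_i[W/H_i]=2\varepsilon_W.$$
The series $\zeta_\xi$ has mark $1$ at the cyclic subgroups. Its mark at $W$ is
$$\frac{(1-t^2)^3}{(1-t^4)(1-t)^2}=1+\frac{2t}{1+t^2}.$$
Thus $\zeta_\xi=1+\xi\,(t-t^3+t^5-\cdots)$.

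### 2.4 Ekedahl invariants

Let $\mathbf A$ be the Grothendieck group of finite abelian groups under direct sum. It is free abelian, and a nonzero group has nonzero class. Let $\widehat{\mathcal M}$ be the completion of $K_0(\mathrm{Var})[\mathbb L^{-1}]$ with respect to dimension.

**Theorem 2.6** ([Ek1], [Ek2]). *There is a natural ring homomorphism $\mathbf K\to\widehat{\mathcal M}$. There are continuous additive maps $h^i\colon\widehat{\mathcal M}\to\mathbf A$, with $\mathbf A$ discrete, such that*
$$h^i(\{X\}\mathbb L^{-m})=[H^{i+2m}(X,\mathbb Z)_{\mathrm{tors}}]$$
*for smooth projective $X$. The invariants $e_i(G):=h^{-i}\{BG\}$ vanish for $i\le1$, and $e_2(G)=[B_0(G)]$.*

Here we have kept only the torsion part of Ekedahl's invariants. Note that (E) forces $e_i(G)=0$ for all $i$.

**Corollary 2.7.** *In Theorem 2.4 suppose that $M\cong\mathbb Z[S']$, and write $\xi=\sum_Ka_K[W/K]$. Then*
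$$e_4(\widehat A\rtimes W)=e_4(W)+\sum_Ka_K[B_0(K)].$$

*Proof.* By Theorem 2.4 and (1), the class of $B(\widehat A\rtimes W)$ in $\widehat{\mathcal M}$ is the convergent sum $\sum_nb(\xi_n)\mathbb L^{-n}$. So its invariant $e_4$ is $\sum_nh^{2n-4}(b(\xi_n))$. Each $b(\xi_n)$ is an integer combination of classes of subgroups of $W$. By Theorem 2.6 the terms with $n\ge2$ vanish, and the first two are as stated. ∎

**Remark 2.8.** The map $x\mapsto\sum_ih^i(x)u^i$ takes values in $\mathbf A((u^{-1}))$ and turns $\mathbb L$ into $u^2$. This target has no $\mathbb Z[u]$-torsion, so the image of $\{BG\}$ in $\mathbf R$ still determines every $e_i(G)$.

### 2.5 Reflection groups

**Lemma 2.9.** *Let $G$ act linearly on a real vector space $V$. Suppose that a normal subgroup $R$ acts faithfully as a reflection group. Then $\{[Z/G]\}=\{[Z/(G/R)]\}$ for every $G/R$-variety $Z$. In particular $\{BG\}=\{B(G/R)\}$.*

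*Proof.* We induct on $|R|$ and may assume $R\ne1$. Replace $V$ by the complexification of $V/V^R$, of dimension $n>0$. The stabilizer $R'$ in $R$ of a nonzero vector is a proper subgroup generated by reflections. Put
$$V'=\{v:R_v=R'\},\qquad N=N_G(R').$$
The stacks $[(V'\times Z)/N]$, one for each $G$-class of such $R'$, stratify $[((V\setminus0)\times Z)/G]$.

By induction, $[(V'\times Z)/N]$ has the same class as $[(V'\times Z)/(N/R')]$. Since $(N\cap R)/R'$ acts freely on $V'$, the latter is the corresponding stratum of $[((V/R\setminus0)\times Z)/(G/R)]$.

By Chevalley's theorem $V/R$ is an affine space of dimension $n$. The group $G/R$ acts linearly on it, once the basic invariants are chosen to span a $G$-stable subspace. Summing over the strata gives
$$(\mathbb L^n-1)\{[Z/G]\}=(\mathbb L^n-1)\{[Z/(G/R)]\}.\qquad∎$$

In particular, products of symmetric groups satisfy (E).

## 3 Groups with rational invariants

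### 3.1 Isogenies

We use the **no-name lemma** [CTS]: if $V$ is a faithful representation of $G$ and $V'$ is any representation, then $\mathbb C(V\oplus V')^G$ is purely transcendental over $\mathbb C(V)^G$.

**Definition 3.1.** An **isogeny** over $W$ is an injective $W$-map $\varphi\colon\mathbb Z[S']\to\mathbb Z[S]$ with finite cokernel $A$. Its **relation** is $[S]-[S']$, and its **group** is $G_\varphi=\widehat A\rtimes W$. It is **large** if $S'$ has a free orbit and $\varphi$ is divisible by some integer $m\ge2$.

Every Brauer relation is the relation of a large isogeny. Indeed, we may add a free orbit to both sides and scale an isomorphism $\mathbb Q[S']\cong\mathbb Q[S]$.

**Proposition 3.2.** *If $W$ satisfies* (N) *and $\varphi$ is large, then $G_\varphi$ satisfies* (N).

*Proof.* The group $W$ acts faithfully on $S'$, hence on $S$. So $G=G_\varphi$ acts faithfully on $\mathbb C^S$. Since $T_S/\widehat A=T_{S'}$, we have
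$$\mathbb C(\mathbb C^S)^G=\mathbb C(T_{S'})^W=\mathbb C(\mathbb C^{S'})^W.$$
The representation $\mathbb C^{S'}$ contains the regular representation of $W$, so this field is rational by the no-name lemma.

The group $\widehat A$ contains $\mu_m^S$, which acts on the axes of $\mathbb C^S$ by distinct characters. So $\mathbb C^S$ is multiplicity-free, and is a summand of the regular representation of $G$. A second use of the no-name lemma finishes the proof. ∎

**Lemma 3.3.** *Symmetric groups satisfy* (N) *and* (E). *Every $p$-group embeds in a $p$-group satisfying* (N) *and* (E).

*Proof.* For $S_n$, use symmetric polynomials with the no-name lemma, and Lemma 2.9.

Put $W_0=1$, and let $W_{k+1}=\mu_p\wr W_k$ be the regular wreath product. This is the group of the large isogeny $p\colon\mathbb Z[W_k]\to\mathbb Z[W_k]$, whose relation is $0$. By Proposition 3.2 and Theorem 2.4, every $W_k$ satisfies (N) and (E).

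A $p$-group $H$ with a central subgroup $C$ of order $p$ embeds in $\mu_p\wr(H/C)$, by the Kaloujnine–Krasner theorem. If $H/C$ embeds in $W_k$, it follows that $H$ embeds in $W_{k+1}$. ∎

### 3.2 Applications to motivic classes

*Proof of **Theorem A**.* By Theorem 1.1 we may choose a $p$-group $H$ of least order with $B_0(H)\ne0$. It is not cyclic, so it has a normal subgroup $N$ with $H/N\cong C_p\times C_p$. Let $H_0,\dots,H_p$ be the subgroups strictly between $N$ and $H$. The induction formula of Theorem 2.1 for $\{N,H_0,\dots,H_p\}$, multiplied by $p$, is the Brauer relation
$$p[H/H]+[H/N]-\textstyle\sum_i[H/H_i].$$

We realize it by an isogeny whose cokernel is a $p$-group. Let $v_1,\dots,v_p$ be a basis of the trivial module $\mathbb Z^p$, and put $v_0=0$. Define
$$\psi\colon\bigoplus_{i=0}^p\mathbb Z[H/H_i]\to\mathbb Z[H/N]\oplus\mathbb Z^p,\qquad hH_i\mapsto\Big(\sum_{gN\subseteq hH_i}gN,\ v_i\Big).$$
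Invert $p$, and let $\nu_i$ and $\nu$ be the sums of all cosets of $H_i$ and of $N$. The $i$th summand splits into its augmentation kernel $I_i$ and the span of $\nu_i$. The permutation module of $H/N$ is the direct sum of the span of $\nu$ and isomorphic images of the $I_i$. The elements $\psi(\nu_i)=(\nu,pv_i)$ form a basis of the invariants of the target. So $\psi$ is an isomorphism over $\mathbb Z[1/p]$.

Embed $H$ in a $p$-group $W$ as in Lemma 3.3. Induce $\psi$ to $W$, add the identity map of $\mathbb Z[W]$, and multiply by $p$. The result is a large isogeny $\varphi$, and $G=G_\varphi$ is a $p$-group. It satisfies (N) by Proposition 3.2. By Corollary 2.7 and the minimality of $H$,
$$e_4(G)=p[B_0(H)]+[B_0(N)]-\sum_i[B_0(H_i)]=p[B_0(H)]\ne0.$$
Hence $\{BG\}\ne1$. ∎

*Proof of **Theorem A′**.* Embed $H$ in $W=S_n$.

(1) The permutation characters of the Young subgroups $S_\lambda$ span the virtual characters of $S_n$ over $\mathbb Z$. So there is a Brauer relation $[W/H]-\sum_\lambda a_\lambda[W/S_\lambda]$. Let $G$ be the group of a large isogeny with this relation. It satisfies (N) by Proposition 3.2. Each $S_\lambda$ satisfies (E), so Corollary 2.7 gives $e_4(G)=[B_0(H)]$.

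(2) Let $\mathcal S\subseteq\mathbf R$ be the span of the classes of groups satisfying (N). It contains $b(\zeta_\xi)$ for every Brauer relation $\xi$ of $W$. It suffices to show that $b(\varepsilon_K)\in\mathcal S$ for every $K\le W$, since $[W/H]$ is a combination of these idempotents.

If $K$ is cyclic, then $b(\varepsilon_K)\in\mathbb Q\cdot 1$ by Corollary 2.3. Otherwise some positive multiple $\xi$ of $\varepsilon_K$ is a Brauer relation. By (1) of Section 2.3, the mark of $\zeta_\xi$ at $K$ differs from its mark at every subgroup not conjugate to $K$. Lagrange interpolation then writes $\varepsilon_K$ as a polynomial in $\zeta_\xi$ over $\mathbb Q(\mathbb L)$. Since $\zeta_\xi^j=\zeta_{j\xi}$, we get $b(\varepsilon_K)\in\mathcal S$. ∎

### 3.3 Applications to Chow groups

Chow groups of classifying spaces have restrictions and transfers. These commute with field extensions and satisfy the double coset formula. Moreover
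$$CH^*B(\mu_p\times H)_F=(CH^*BH_F)[c]/(pc),$$
where $c$ is the first Chern class of the standard character of $\mu_p$. See [Tot2, Chapter 2].

**Proposition 3.4.** *Let $S$ be a $W$-set, and suppose that the stabilizer $H$ of some $s\in S$ is a $p$-group. If $G=\mu_p^S\rtimes W$ satisfies* (K), *then so does $H$.*

*Proof.* Fix $F$ and $x\in CH^iBH_F$ with $i>0$. Let $G_s=\mu_p^S\rtimes H$, with projection $\pi$ to $H$. Let $\chi_s$ be the character by which $G_s$ acts on the $s$th axis of $\mathbb C^S$. Put
$$y=\operatorname{tr}_{G_s}^G\big(c_1(\chi_s)\,\pi^*x\big)\in CH^{i+1}BG_F.$$

Restrict $y$ to $J=\mu_p^{\{s\}}\times H$. The double cosets correspond to the $H$-orbits on the orbit of $s$. The term of a point $s'\ne s$ has the factor $c_1(\chi_{s'})$, restricted to $\mu_p^{\{s\}}\times H_{s'}$. That subgroup acts trivially on the $s'$th axis, so the term vanishes. Therefore $\operatorname{res}_Jy=cx$.

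By (K) the class $y$ is defined over $\mathbb C$, hence so is $cx$. Taking the coefficient of $c$ shows that $x$ is defined over $\mathbb C$ modulo $p$. So the cokernel of $CH^iBH\to CH^iBH_F$ is $p$-divisible. By transfer it is also killed by $|H|$, so it is zero. ∎

*Proof of **Theorem B**.* Take a $p$-group $H$ with $B_0(H)\ne0$, and embed it in a $p$-group $W$ as in Lemma 3.3. Let $S=W/H\sqcup W$ and $G=\mu_p^S\rtimes W$. This is the group of the large isogeny $p\colon\mathbb Z[S]\to\mathbb Z[S]$, whose relation is $0$. It satisfies (N) by Proposition 3.2 and (E) by Theorem 2.4. It fails (K) by Proposition 3.4 and Theorem 1.1. ∎

## 4 Explicit induction formulae for motivic classes

In this section all equalities of classes are in $\mathbf R$.

### 4.1 Hypo-elementary induction

We need three facts about lattices, all of which can be found in [CR].

- **Conlon.** $\mathbb Z_p[S]\cong\mathbb Z_p[S']$ if and only if $|S^K|=|S'^K|$ for every $p$-hypo-elementary subgroup $K$.
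- **Roiter.** If two $\mathbb ZW$-lattices are isomorphic over every $\mathbb Z_p$, then either embeds in the other with finite index prime to any given positive integer.
- **Swan.** Finitely generated projective $\mathbb ZW$-modules are locally free, and the group $\operatorname{Cl}(W)=\widetilde K_0(\mathbb ZW)$ is finite.

Call a finite $W$-module $A$ **coprime** if $|A|$ is prime to $|W|$. Write $A=\mathbb Z[S]/M$ with $S$ a free $W$-set. Then $M$ is projective, and we put $[A]=-[M]\in\operatorname{Cl}(W)$. This is well defined by Schanuel's lemma, and is additive on direct sums. By Swan and Roiter, every class is $[A]$ for some $A$ of order prime to any given positive integer.

**Lemma 4.1.** *For coprime $A$, the map $b^A$ depends only on $[A]$.*

*Proof.* Let $A=\mathbb Z[S]/M$ and $A'=\mathbb Z[S']/M'$ have the same class. After adding free orbits to $S$ and $S'$, and the corresponding free modules to $M$ and $M'$, we may assume $M\cong M'$. Then $S\cong S'$. Theorem 2.4 gives $b^A(x\theta_S)=b^{A'}(x\theta_S)$, and $\theta_S$ is a unit. ∎

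**Theorem 4.2.** *If $K\le W$ is not hypo-elementary, then $b(\varepsilon_K)=0$.*

*Proof.* Let $\xi=[S]-[S']$ be a positive multiple of $\varepsilon_K$. By Conlon and Roiter, $\xi$ is the relation of an isogeny with coprime cokernel $A$. Let $h=|\operatorname{Cl}(W)|$. Then $[A^{\oplus h}]=0$, so Lemma 4.1 and Theorem 2.4 give $b(x)=b(x\zeta_\xi^h)$ for all $x$. Taking $x=\varepsilon_K$, we get
$$\big(m_K(\zeta_\xi)^h-1\big)\,b(\varepsilon_K)=0.$$
The first factor is a rational function whose expansion begins with $h\,m_K(\xi)\,t\ne0$. So it is invertible in $\mathbb Q(\mathbb L)$. ∎

*Proof of **Theorem C**.* By Theorem 2.1, the element $1-\sum_Hw_H[G/H]$ is a combination of idempotents $\varepsilon_K$ with $K\notin\mathscr C$. Apply $b$ and use Theorem 4.2. ∎

### 4.2 Primary parts

For $x,y\in\mathbb Q\otimes\Omega(G)$, write $x\equiv_py$ if their marks agree at all $p$-hypo-elementary subgroups. Induction and inflation preserve this relation. So does the map $[S]\mapsto[N\backslash S]$ for a normal subgroup $N$, by Conlon's theorem and passage to coinvariants.

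Let $\eta_p$ be the sum of the $\varepsilon_K$ over the classes of $p$-hypo-elementary subgroups. Theorem 2.1 gives $\eta_p=\sum_Kw_K[G/K]$, summed over these subgroups. Counting orbits by Burnside's lemma gives $\sum_Kw_K=1$. Define a linear map by $\bar b[G/K]=\{BK\}-1$. The **$p$-primary part** of $G$ is
$$\delta_p(G):=\bar b(\eta_p)=\sum_Kw_K\big(\{BK\}-1\big).$$
If $G$ is itself $p$-hypo-elementary, then $\delta_p(G)=\{BG\}-1$.

**Proposition 4.3.**

1. $\{BG\}-1=\sum_p\delta_p(G)$, *and $\delta_p(G)=0$ when $p\nmid|G|$.*
2. *If $1\equiv_p\sum a_K[G/K]$, then $\delta_p(G)=\sum a_K\delta_p(K)$.*
3. *If $N$ is a normal $p'$-subgroup, then $\delta_p(G)=\delta_p(G/N)$.*
4. *If $A$ is a coprime $W$-module, then $b^A=b$.*
5. *If the Sylow $p$-subgroups of $G$ are abelian, then $\delta_p(G)=0$.*
6. $1+\delta_p(G\times G')=(1+\delta_p(G))(1+\delta_p(G'))$.
7. *If $D$ is a direct summand of a permutation $\mathbb F_pW$-module, then $\{B(D\rtimes W)\}=\{BW\}$ and $\delta_p(D\rtimes W)=\delta_p(W)$.*

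*Proof.* (1) For cyclic $K$ we have $\bar b(\varepsilon_K)=0$ by Corollary 2.3. For non-cyclic $K$ we have $\bar b(\varepsilon_K)=b(\varepsilon_K)$ by Burnside's lemma, and this vanishes unless $K$ is hypo-elementary. A non-cyclic hypo-elementary group is $p$-hypo-elementary for exactly one prime $p$, which divides its order.

(2) Frobenius reciprocity gives $\bar b(\eta_p[G/K])=\delta_p(K)$. Multiply the congruence by $\eta_p$ and apply $\bar b$.

(3) Let $K$ be $p$-hypo-elementary, with image $\bar K$ in $\bar G=G/N$. A linear character of $K$ with kernel $O_p(K)$ is faithful on $K\cap N$. So $\{BK\}=\{B\bar K\}$ by Corollary 2.3. Now apply (2) to $1\equiv_p\sum w_K[\bar G/\bar K]$.

(4) Put $g(A)=\{B(\widehat A\rtimes W)\}-\{BW\}$, and let $A_p$ be the $p$-part of $A$. By (1) and (3),
$$g(A)=\sum_{p\,\mid\,|A|}\delta_p(\widehat{A_p}\rtimes W).$$
Thus $g$ is additive on direct sums of modules of relatively prime orders. By Lemma 4.1 it depends only on $[A]$, and any two classes have representatives of relatively prime orders. So $g$ is a homomorphism from the finite group $\operatorname{Cl}(W)$ to a rational vector space, and $g=0$. The same argument applies to every subgroup of $W$.

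(5) Every $p$-hypo-elementary subgroup is $P\rtimes C$, with $P$ abelian and $C$ cyclic of order prime to $p$. It has class $1$ by (4) and Corollary 2.3.

(6) If $K$ and $K'$ are $p$-hypo-elementary, then (1) and (5) give $1+\delta_p(K\times K')=\{BK\}\{BK'\}$. Apply (2) to
$$1\equiv_p\sum_{K,K'} w_Kw_{K'}[(G\times G')/(K\times K')].$$

(7) Write $D=\widehat A$, with $A$ a summand of $\mathbb F_p[S]$. Let $M$ be the kernel of $\mathbb Z[S]\to A$. Every $W$-endomorphism of $\mathbb F_p[S]$ lifts to $\mathbb Z_p[S]$, so idempotents lift. Hence there is a decomposition $\mathbb Z_p[S]=M_1\oplus M_2$ with $M\otimes\mathbb Z_p=pM_1\oplus M_2$.

So $M$ is isomorphic to $\mathbb Z[S]$ at every prime. By Roiter, it embeds in $\mathbb Z[S]$ with a coprime cokernel $A'$. Theorem 2.4 and (4) give $b^A=b^{A'}=b$, which proves the first claim.

If $K\le W$ is $p$-hypo-elementary, then so is $D\rtimes K$, and the two have the same class. The second claim follows by inflating $1\equiv_p\sum w_K[W/K]$ and applying (2). ∎

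Call $(E,H)$ a **local pair** in $G$ if $E$ is a nontrivial elementary abelian $p$-subgroup, $C_G(E)\le H\le N_G(E)$, and $H/C_G(E)$ is a cyclic $p'$-group.

**Lemma 4.4.** *If $\delta_p(H)=0$ for every local pair $(E,H)$ in $G$, then $\delta_p(G)=0$.*

*Proof.* Call an element of a Burnside ring **projective** if its mark at $K$ vanishes whenever $O_p(K)\ne1$. Multiplying by $\eta_p$ shows that a projective element is congruent to a combination of transitive sets with cyclic $p'$-stabilizers.

Let $\mathcal A$ be the poset of nontrivial elementary abelian $p$-subgroups. Its Lefschetz invariant $\Lambda(\mathcal A)$ is the alternating sum of the $G$-sets of chains, and has marks $\chi(\mathcal A^K)$. The poset $\mathcal A^K$ is contractible when $O_p(K)\ne1$ (see [Web], [TW]). So $\Lambda(\mathcal A)-1$ is projective. Sorting chains by their top term gives
$$\Lambda(\mathcal A)=\sum_{E\in G\backslash\mathcal A}\operatorname{ind}_{N_G(E)}^G\big(1-\Lambda(\mathcal A_{<E})\big).$$

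The element $1-\Lambda(\mathcal A_{<E})$ is inflated from $N_G(E)/C_G(E)$, where it is projective. Indeed, let $K$ be a subgroup of this quotient with $Q=O_p(K)\ne1$. The inclusions $F\ge F^Q\le E^Q$ contract $(\mathcal A_{<E})^K$.

Thus $1$ is congruent to a combination of sets $G/H$, each with $H$ cyclic or belonging to a local pair. Apply Proposition 4.3(2). ∎

### 4.3 Alternating groups

For a finite set $X$, put $Y(X)=\operatorname{Alt}(X)$ if $p$ is odd, and $Y(X)=\operatorname{Sym}(X)$ if $p=2$.

**Proposition 4.5.** *Suppose that $G\le\operatorname{Sym}(X)$ permutes the parts of a partition $X=\bigsqcup X_i$, and contains $Y=\prod Y(X_i)$ with index prime to $p$. Then $\delta_p(G)=0$.*

*Proof.* We induct on $|X|$. By Lemma 4.4 it suffices to treat a local pair $(E,H)$. Since $Y$ is normal of index prime to $p$, it contains $E$.

For an $E$-orbit $O$, let $E_O$ be the image of $E$ in $\operatorname{Sym}(O)$. Then $D=\prod_OE_O$ lies in $C_Y(E)$ and is normal in $H$. It acts simply transitively on the transversals of the $E$-orbits. So $H=D\rtimes H_0$, where $H_0$ is the stabilizer of a transversal $\bar X\subset X$.

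The group $H_0$ permutes the summands $E_O$ of $D$. The stabilizer of a summand acts on it through a subgroup of the $p'$-group $H/C_G(E)$. Hence $D$ is a summand of a permutation module, and $\delta_p(H)=\delta_p(H_0)$ by Proposition 4.3(7).

Partition $\bar X$ by putting two points together when they lie in the same $X_i$ and have the same stabilizer in $E$. Call the parts $\bar X_j$; they are permuted by $H_0$. Every permutation of a part $\bar X_j$ extends $E$-equivariantly to $X$, and even permutations extend to even ones. This gives
$$Y_0:=\prod_jY(\bar X_j)\ \le\ H_0\cap C_Y(E)\ \le\ \prod_j\operatorname{Sym}(\bar X_j).$$

The subgroup $C_Y(E)$ is normal in $H$ of index prime to $p$. So $Y_0$ has index prime to $p$ in $H_0$. The kernel of $H_0$ on $\bar X$ meets $Y_0$ trivially, so it is a $p'$-group. By Proposition 4.3(3) we may replace $H_0$ by its image in $\operatorname{Sym}(\bar X)$. Since $|\bar X|<|X|$, induction gives $\delta_p(H_0)=0$. ∎

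*Proof of **Theorem D**.* The claim about abelian Sylow subgroups follows from Proposition 4.3(1) and (5). For odd $p$, Proposition 4.5 gives $\delta_p(A_n)=0$. It remains to prove $\delta_2(A_n)=0$, which we do by induction on $n$.

Let $(E,H)$ be a local pair in $A_n$ for $p=2$. Put $C=C_{S_n}(E)$ and $\tilde H=CH$. Then $H=\tilde H\cap A_n$, and $(E,\tilde H)$ is a local pair in $S_n$. The proof of Proposition 4.5 gives $\tilde H=D\rtimes H_0$, with $\delta_2(\tilde H)=\delta_2(H_0)=0$.

Let $X_0$ be the fixed set of $E$. For $F<E$, let $m_F$ be the number of orbits with stabilizer $F$. Then
$$C=\operatorname{Sym}(X_0)\times\prod_{F<E}(E/F)\wr S_{m_F}.$$
The factors with $|E:F|\ge4$ consist of even permutations. A factor with $|E:F|=2$ is a Weyl group of type $B_{m_F}$, and its even permutations form the Weyl group $R_F$ of type $D_{m_F}$. Let $\mathcal F$ be the set of subgroups $F$ of index two with $m_F>0$.

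**Case 1: $\mathcal F$ is empty.** We have $\tilde H=\operatorname{Sym}(X_0)\times J$, where $J$ is the pointwise stabilizer of $X_0$. Propositions 4.3(6) and 4.5 give $\delta_2(J)=0$. The subgroup $J\cap C$ has odd index in $J$ and consists of even permutations, so $J\le A_n$. Hence $H=\operatorname{Alt}(X_0)\times J$. As $|X_0|<n$, induction and Proposition 4.3(6) give $\delta_2(H)=0$.

**Case 2: $\mathcal F$ is not empty.** Now $D$ contains an odd permutation, so $H/(H\cap D)\cong H_0$. By Proposition 4.3(3), the groups $H$ and $H_0$ have the same primary parts at odd primes. The normal subgroup $H_0\cap C$ of $H_0$ is a reflection group on $\mathbb R^{\bar X}$, with cyclic quotient. So $\{BH_0\}=1$ by Lemma 2.9. Since $\delta_2(H_0)=0$, the odd primary parts sum to zero, and
$$\delta_2(H)=\{BH\}-1.$$

We compute $\{BH\}$ by passing to quotients three times.

First let $D'=\prod_{|O|\ge4}E_O$, which lies in $H$. As before, $H=D'\rtimes H'$, where $H'$ stabilizes a transversal $\bar X'$ of the orbits of size at least four. Proposition 4.3(7) gives $\{BH\}=\{BH'\}$.

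Next, $H'$ acts on the direct sum of $\mathbb R^{\bar X'}$ and the lines $\mathbb R(x-x')$ attached to the orbits $\{x,x'\}$ of size two. The normal subgroup
$$R=\prod_{F\in\mathcal F}R_F\times\prod_{|E:F|\ge4}S_{m_F}$$
acts faithfully as a reflection group. Lemma 2.9 gives $\{BH'\}=\{B\Gamma\}$, where $\Gamma=H'/R$.

Finally, write $\epsilon\colon\operatorname{Sym}(X_0)\to\mathbb F_2$ for the parity. The group $\Gamma$ has the normal subgroup
$$\Big\{(\sigma,v)\in\operatorname{Sym}(X_0)\times\mathbb F_2^{\mathcal F}:\ \textstyle\sum_Fv_F=\epsilon(\sigma)\Big\},$$
with cyclic quotient of odd order. It permutes $\mathcal F$ through this quotient. So the indicator $v_0$ of one orbit in $\mathcal F$ is invariant and has odd weight. The elements $(\sigma,\epsilon(\sigma)v_0)$ therefore form a normal subgroup of $\Gamma$, which acts faithfully on $\mathbb R^{X_0}$ as a reflection group.

The quotient by this subgroup has an elementary abelian normal $2$-subgroup with cyclic quotient of odd order. All its Sylow subgroups are abelian, so it has class $1$. By Lemma 2.9, $\{B\Gamma\}=1$.

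Thus $\delta_2(H)=0$ in both cases, and Lemma 4.4 completes the proof. ∎

**Question.** Does $\{BA_n\}=1$ hold in $\mathbf K$? Our proof divides by polynomials in $\mathbb L$, by group orders and by class numbers, so it does not decide this. We also leave open whether (E) implies stable rationality.
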